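\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{state}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{A path formula for Kostka polynomials in all types}
\author{Claude}
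\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $G$ be a simply connected complex simple group with root system $R$. To two dominant weights Lusztig \cite{Lu} attached the Kostka polynomial $m_{\lambda\mu}(t)$, a $t$-analogue of the multiplicity of $\mu$ in the irreducible representation $V_\lambda$. For $\mu=0$ it records Kostant's generalized exponents of $V_\lambda$ \cite{Ko,He}. It is defined by an alternating sum, yet its coefficients are non-negative. The problem that motivates Ion's paper \cite{Ion} is to find a formula with non-negative terms that is the same for all root systems.

The formulas known so far depend on the type. In type $A$ there is the charge of Lascoux and Sch\"utzenberger \cite{LS}, which is recovered in \cite{Ion} for the generalized exponents of small representations. Generalized exponents in the other classical types are treated in \cite{LL,JK}. Choi, Kim and Lee \cite{CKL} treat type $C$ and the spin weights of type $B$. There is also a charge in type $C_2$ \cite{PT} and a positive algorithm in type $G_2$ \cite{MPR}. Patimo's wall crossing \cite{Pa} is uniform, but it requires injections between weight spaces of crystals, and these have been constructed only in types $A$ and $C_2$. We know of no non-negative formula for general weights in types $F_4$, $E_6$, $E_7$, $E_8$.

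We give a formula for all types and all dominant weights. It is a sum over piecewise linear paths in the dominant chamber. Each segment carries a \emph{label}, which is an adjoint orbit together with a suitable representation of its stabilizer. If an element of the orbit has Jordan decomposition $z+f$, and $h$ is the neutral element of an $\mathfrak{sl}_2$-triple for $f$, the position at time $s$ is the dominant conjugate of $z+sh/2$. The role of charge is played by the kinetic energy
$$\cE(\pi)=\int_0^\infty |h/2|^2\,ds.$$
A path is counted with a weight $n(\pi)$, the product of the \emph{transition numbers} met along it. A transition number is the dimension of a space of logarithmic forms on an affine variety built from two Slodowy slices. See Definitions \ref{label}, \ref{transition} and \ref{path} for these notions, and Section \ref{labels} for the initial label $\Om_\mu$. Our main result (Theorem \ref{main}) is the following.

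\begin{state}\label{T1}
For all dominant weights $\lambda$ and $\mu$,
$$m_{\lambda\mu}(t)=\sum_\pi n(\pi)\,t^{\cE(\pi)-|R^+|},$$
where $\pi$ runs over the paths that start with the label $\Om_\mu$ and end at $\lambda+2\rho$.
\end{state}

The transition numbers do not involve $\lambda$ or $\mu$, and they amount to finitely many data (Proposition \ref{regular}, Theorem \ref{finite} and Section \ref{partitions}).

\begin{state}\label{T2}
{\rm(a)} In the interior of the chamber the transition numbers are $0$ or $1$, according to an explicit rule. The paths of non-zero weight in Theorem \ref{T1} that avoid the walls for $s>0$ correspond to distinct Kostant partitions of $\lambda-\mu$. Each contributes $t$ raised to its number of parts.

{\rm(b)} For each root system, all transition numbers are entries of a finite list of finite matrices.

{\rm(c)} A path of non-zero weight changes its label at most $(2|R^+|+1)(|R^+|+1)$ times, and its weight is bounded by a constant depending only on $R$.
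\end{state}

Ion also points to the need for explicit results on the rings of functions on other nilpotent orbits \cite[\S1.6]{Ion}. For these only the initial label changes (Theorem \ref{orbits}). Let $\cO=Gf$ be a nilpotent orbit, $\widetilde\cO$ its universal cover, and $\sigma$ an irreducible representation of $\pi_1(\cO)$. Put $\C[\cO,\sigma]=(\C[\widetilde\cO]\otimes\sigma)^{\pi_1(\cO)}$, graded so that linear functions have degree one.

\begin{state}\label{T3}
The graded multiplicity of $V_\lambda$ in $\C[\cO,\sigma]$ is
$$\sum_\pi n(\pi)\,t^{\cE(\pi)-\frac12\dim\cO},$$
where $\pi$ starts with the label given by $(f,\sigma)$ and ends at a weight $\zeta$ such that $\zeta-\sum_{(\beta,\zeta)>0}\beta=\lambda$.
\end{state}

Alternating formulas for functions on orbits and on certain covers can be found in \cite{Mc,GLS}.

In one respect Theorem \ref{T1} gives less than the charge formula. On the walls, the transition numbers are dimensions and not cardinalities, so we do not obtain a statistic on a crystal. They can be computed by linear algebra with characters (Section \ref{compute}), but we tabulate them only for $G_2$, where all of them are $0$ or $1$.

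The proof deforms the generating series of the $m_{\lambda\mu}(t)$ into Weyl characters, one critical time after another. Interpolating by removing roots is an idea of \cite{BMPS,LPP}, and a cancellation down to Kostant partitions was proposed in \cite{LLS}. The shape of the answer was suggested by Littelmann's model \cite{Li}, although the paths are different. At a critical time we identify a class in equivariant $K$-theory through bounds on its weights. This technique comes from stable envelopes \cite{Ok} and window categories \cite{HL}. Lemmas \ref{fixed} and \ref{unique} are variants, with coefficients in a local system, of the characterization of motivic Chern classes by Feh\'er, Rim\'anyi and Weber \cite{FRW}; fractional twists of those classes are due to Koncki and Weber \cite{KW}. The non-negativity of $m_{\lambda\mu}(t)$ is not used, and so receives a new proof.

\section{Preliminaries}

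\subsection{} Let $\g=\Lie G$, and let $T$ be a maximal torus with Lie algebra $\h$. We write $W$ for the Weyl group, $P$ for the weight lattice, $R^+$ for the positive roots, $N$ for their number and $2\rho$ for their sum. Fix an invariant form $(\cdot,\cdot)$ on $\g$ that is rational and positive definite on the coroot lattice. It identifies $\h$ with $\h^*$, and we put $\h_\Q=P\otimes\Q$. An element of $\g$ is \emph{rational} if it is conjugate to an element of $\h_\Q$. Superscripts denote centralizers and sums of eigenspaces, as in $G^\xi$ or $\g^{h<0}$.

Let $\chi_\lambda$ be the character of $V_\lambda$. By Weyl's formula, Lusztig's definition can be written as
\begin{equation}\label{kostka}
\sum_\lambda m_{\lambda\mu}(t)\chi_\lambda=\sum_{w\in W}w\Big(e^\mu\prod_{\beta\in R^+}\frac1{(1-te^\beta)(1-e^{-\beta})}\Big).
\end{equation}

\subsection{}\label{graded} For $\xi\in\h_\Q$ and a rational number $s>0$, put
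$$L=G^\xi,\qquad \fl=\Lie L,\qquad X=\g^{\xi=-s}.$$
The weights of $X^*$ are the roots $\beta$ with $(\beta,\xi)=s$. We recall some standard facts; see \cite{Lu2}. The elements of $X$ are nilpotent. Each nilpotent $G$-orbit meets $X$ in finitely many $L$-orbits, which are open and closed in the intersection. Every $f\in X$ lies in an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fl$ and $[\xi,e]=se$, unique up to conjugation by $L^f$. The zero triple is allowed. The element
$$z=\xi-sh/2$$
is rational and commutes with the triple. Let $Z$ be the centralizer of $z,e,h,f$ in $G$, and put
\begin{gather*}
L_0=L^z,\qquad X_0=X^z,\qquad X^+=X^{z>0},\qquad X^-=X^{z<0},\\
U^+=\exp\fl^{z>0},\qquad U^-=\exp\fl^{z<0},\qquad Q^\pm=L_0U^\pm.
\end{gather*}
The group $Z$ is reductive and $L^f=Z\ltimes(L^f\cap U^+)$. The orbit $L_0f\cong L_0/Z$ is open in $X_0$.

The \emph{slice} at $f$ is $S=f+X^e$, which we regard as a $Z$-module with origin $f$. The eigenvalues of $h$ on $X^e$ are non-negative, so those of $z$ are negative. Thus $z$ generates a central one-parameter subgroup of $Z$ that contracts $S$ to $f$. Since $X=[\fl,f]\oplus X^e$, it follows that the action map $L\times S\to X$ is smooth, that $S\cap Lf=\{f\}$, and that every orbit meeting $S$ has $f$ in its closure.

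\begin{Lm}\label{Ypm}
Let $Y^\pm=L\times^{Q^\pm}(L_0f+X^\pm)$. As $L$-varieties over $X$, we have $Y^+\cong Lf$ and $Y^-\cong L\times^ZS$. In particular, $Y^-$ is affine.
\end{Lm}
\begin{proof}
By $\mathfrak{sl}_2$-theory, $[\fl^{z>0},f]=X^+$. Orbits of unipotent groups on affine varieties are closed, so $U^+f=f+X^+$. Hence $L_0f+X^+=Q^+f$, and the first claim follows from $L^f\subset Q^+$.

Similarly, ${\rm ad}\,f$ is injective on $\fl^{z<0}$ and $X^-=[\fl^{z<0},f]\oplus X^e$. The action map $U^-\times S\to f+X^-$ is therefore an isomorphism on tangent spaces at $(1,f)$. Both sides are affine spaces contracted by $z$ and the map is equivariant, so it is an isomorphism, as in \cite[Lemma 2.1]{GG}. Thus $Y^-=L\times^{ZU^-}(f+X^-)=L\times^ZS$.
\end{proof}

\subsection{}\label{log} Let $Y$ be a smooth variety of pure dimension $d$, and $\cS$ a local system on $Y$ with finite monodromy. Suppose that $Y$ is the complement of a normal crossing divisor in a smooth variety $\bar Y$. Choose local coordinates $x_1,\dots,x_d$ in which the divisor is a union of coordinate hyperplanes, and call the corresponding $x_j$ \emph{boundary coordinates}. We define two locally free extensions $\cF^-\supset\cF^+$ of $\omega_Y\otimes\cS$ by the local generators
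\begin{equation}\label{generators}
x_1^{r_1}\cdots x_d^{r_d}\,\varphi\;\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}.
\end{equation}
Here $\varphi$ runs over a basis of multivalued flat sections that diagonalizes the local monodromy, and the $r_j$ make \eqref{generators} single valued. For the boundary coordinates we take $r_j\in[0,1)$ in the case of $\cF^-$, and $r_j\in(0,1]$ in the case of $\cF^+$. For the other coordinates $r_j=1$. Thus $\cF^-$ consists of the logarithmic forms and $\cF^+$ of the locally square integrable ones.

If $\bar Y$ is projective, Deligne's degeneration theorem \cite[\S3.2]{De}, applied to a finite cover that trivializes $\cS$, gives
\begin{equation}\label{hodge}
H^i(\bar Y,\cF^-)=F^dH^{d+i}(Y,\cS),
\end{equation}
where $F$ is the Hodge filtration. In particular, the space of global logarithmic forms
$$\Lambda(Y,\cS)=H^0(\bar Y,\cF^-)=F^dH^d(Y,\cS)$$
does not depend on the compactification. A connected group acting on $(Y,\cS)$ acts trivially on it. If $Y$ is affine, it has no cohomology above degree $d$, so \eqref{hodge} vanishes for $i>0$.

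Restriction to a dense open subset is injective on $\Lambda$. Moreover $\Lambda(\C\times Y_0,\cS)=F^dH^d(Y_0,\cS)=0$, since $\dim Y_0<d$.

\section{Paths}

\subsection{}\label{labels} We start with the labels.

\begin{Def}\label{label}
A label is the $G$-conjugacy class $\Om$ of a tuple $(z,e,h,f,\sigma)$. Here $z$ is a rational element, $(e,h,f)$ is an $\mathfrak{sl}_2$-triple commuting with $z$, and $\sigma$ is an irreducible representation of their common centralizer $Z$ on which each $y\in\Lie Z$ acts by the scalar $(z,y)$.
\end{Def}

In other words, $\sigma$ is a prequantization of the orbit of $z+f$ in the sense of Kostant \cite{Ko2}, with vector bundles allowed. We use representatives with $z,h\in\h$ and put
$$v=h/2,\qquad \xi(s)=z+sv.$$
The \emph{position} of $\Om$ at time $s$ is the dominant conjugate of $\xi(s)$. Since $h=[e,f]$ is orthogonal to $\Lie Z$, we have $(z,y)=(\xi(s),y)$ for all $y\in\Lie Z$ and all $s$.

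For a dominant weight $\mu$, the label $\Om_\mu$ is defined as follows. Take $z=\mu$ and $f$ principal in $\g^\mu$. Then $Z$ is the center of $G^\mu$, and we take $\sigma=e^\mu|_Z$.

\subsection{}\label{vertex} Fix a dominant $\xi\in\h_\Q$ and a rational $s>0$, and keep the notation of Section \ref{graded}. The labels with position $\xi$ at time $s$ are the $L$-conjugacy classes of pairs $(f,\sigma)$, where $f\in X$ and $\sigma$ is an irreducible representation of $Z$ with differential $(\xi,\cdot)$.

Let $\tilde L\to L$ be the connected finite cover whose maximal torus has character lattice $P+\Z\xi$. Then $e^\xi$ is a character of $\tilde L$. Let $\tilde Z$ be the preimage of $Z$. The representation
$$\tau=\sigma\otimes e^{-\xi}$$
factors through the finite group $\pi_0(\tilde Z)$. One obtains in this way exactly the irreducible representations of $\pi_0(\tilde Z)$ on which $\ker(\tilde L\to L)$ acts by $e^{-\xi}$. In particular there are finitely many labels at $(\xi,s)$. Since $Y^\pm=\tilde L\times^{\tilde ZU^\pm}(f+X^\pm)$, the representation $\tau$ defines $\tilde L$-equivariant local systems $\cS_\tau$ on $Y^+$ and on $Y^-=L\times^ZS$.

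\begin{Def}\label{transition}
Let $\Om=(f,\sigma)$ and $\Om'=(f',\sigma')$ be labels with position $\xi$ at time $s$, and let
$$Y(f,f')=\{[g,x]\in L\times^ZS\mid gx\in S'\}.$$
The transition number from $\Om$ to $\Om'$ is
$$n_s(\Om,\Om')=\dim\Hom_{\tilde Z'}\big(\tau',\Lambda(Y(f,f'),\cS_\tau)\big).$$
\end{Def}

Primed symbols refer to $\Om'$. The variety $Y(f,f')$ is affine by Lemma \ref{Ypm}, and smooth because $L\times S'\to X$ is smooth. The group $\tilde Z'$ acts on it by left multiplication.

\begin{Def}\label{path}
A path is a right continuous step function $\pi$ from $[0,\infty)$ to the set of labels, with finitely many jumps, all at rational times, such that the position of $\pi(s)$ at time $s$ is continuous and the last label has $f=0$. The position of the last label is the end of $\pi$. The energy and the weight of $\pi$ are
$$\cE(\pi)=\int_0^\infty|v_{\pi(s)}|^2ds,\qquad n(\pi)=\prod_{s\in\Q_{>0}}n_s\big(\pi(s-0),\pi(s)\big).$$
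\end{Def}

The product includes the times at which the label does not change. Only finitely many factors differ from $1$, by Lemma \ref{grid} below and because $X=0$ for large $s$.

\subsection{} We record two properties of the transition numbers.

\begin{Lm}\label{torus}
If $Z^\circ$ is a torus and $n_s(\Om,\Om')\ne0$, then $(Z')^\circ$ is a torus.
\end{Lm}
\begin{proof}
Otherwise $Z'$ contains a copy of the additive group. Its stabilizers on $Y(f,f')$ are conjugate to subgroups of $Z$, so they are trivial. An irreducible affine variety with a non-trivial action of the additive group has a dense open subset of the form $\C\times Y_0$. Hence $\Lambda(Y(f,f'),\cS_\tau)=0$ by Section \ref{log}.
\end{proof}

Suppose now that $\xi$ is regular, so that $L=T$, and let $B=\{\beta\in R\mid(\beta,\xi)=s\}$. No difference of two elements of $B$ is a root. Hence they make pairwise non-acute angles and, lying in an open half-space, are linearly independent. The orbits in $X$ correspond to the subsets $A\subset B$, with $f$ a sum of root vectors of weights $-\beta$, $\beta\in A$. The velocity $v=v_A$ is the vector in the span of $A$ with $(\beta,v_A)=1$ for all $\beta\in A$. Its coefficients in the basis $A$ are positive.

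The group $Z$ is the common kernel of the roots in $A$. Thus $\sigma=e^\nu|_Z$ for some $\nu\in P$ with
$$\xi=\nu+\sum_{\beta\in A}a_\beta\beta,$$
and $\nu$ is unique modulo $\Z A$. We write the label as $(A,a)$, with $a_\beta\in\Q/\Z$ and $a_\beta=0$ for $\beta\notin A$.

\begin{Prop}\label{regular}
For regular $\xi$, the transition number from $(A,a)$ to $(A',a')$ is $1$ if $A\cup A'=B$ and $a=a'$. Otherwise it is $0$.
\end{Prop}
\begin{proof}
Let $x_\beta$, $\beta\in B$, be the coordinates on $X$. Then $T\times^ZS$ is the open set where $x_\beta\neq0$ for $\beta\in A$, and $S'$ is given by $x_\beta=1$ for $\beta\in A'$. Hence
$$Y(f,f')\cong(\C^*)^{A\setminus A'}\times\C^{B\setminus(A\cup A')},$$
and $\cS_\tau$ has the flat section $\prod x_\beta^{a_\beta}$. The space $\Lambda$ vanishes unless $A\cup A'=B$ and $a_\beta\in\Z$ for $\beta\in A\setminus A'$. In that case choose $\nu$ so that these $a_\beta$ are zero. Then $\Lambda$ is spanned by $\bigwedge dx_\beta/x_\beta$, and $\tilde Z'$ acts on it by $e^{\nu-\xi}$.
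\end{proof}

\section{The local identity}

\subsection{} Let $\Gamma$ be a reductive group, possibly disconnected, and let $\gamma:\C^*\to\Gamma$ be central. Let $S$ be a $\Gamma$-module such that all weights of $\gamma$ on $S^*$ are positive. A class $\alpha$ in the equivariant Grothendieck group $K^\Gamma(S)$ has a derived fiber $\alpha|_0$ at the origin, and an Euler character
$$\chi_\alpha(g)=\frac{\tr(g,\alpha|_0)}{\det(1-g\mid S^*)}.$$
We call $\alpha$ \emph{balanced} if, for every $a\in\Gamma$ of finite order, the rational function $u\mapsto\chi_\alpha(a\gamma(u))$ has finite limits at $0$ and $\infty$. Elements of finite order are Zariski dense. So this means that the $\gamma$-weights of the virtual module $\alpha|_0$ lie between $0$ and the weight of $\det S^*$. The limit at $0$ is then the trace of $a$ on the weight zero part of $\alpha|_0$, which we denote by $\ell(\alpha)$.

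\begin{Lm}\label{fixed}
Let $Y\subset\bar Y$ and $\cS$ be as in Section \ref{log} and $\Gamma$-equivariant. Let $p:\bar Y\to S$ be projective and equivariant, and put $\alpha^\pm=[Rp_*\cF^\pm]$.
\begin{enumerate}
\item[(a)] The classes $\alpha^\pm$ are balanced.
\item[(b)] If no component of $\bar Y$ is mapped to $0$, then $\ell(\alpha^+)=0$.
\item[(c)] If $Y$ is affine, then $\ell(\alpha^-)=\Lambda(Y,\cS)$.
\end{enumerate}
\end{Lm}
\begin{proof}
Fix $a$. For $u$ of infinite order, the fixed points of $g=a\gamma(u)$ on $\bar Y$ are the common fixed points of $a$ and $\gamma$. They form a smooth projective variety lying over $0$. By the Lefschetz formula \cite[\S5.11]{CG}, $\chi_{\alpha^\pm}(g)$ is the sum over its components $C$ of
\begin{equation}\label{lefschetz}
\int_C\frac{\ch_g(\cF^\pm)\td(C)}{\ch_g\big(\sum_i(-1)^i\bigwedge^iN_C^*\big)}.
\end{equation}
Here $N_C$ is the normal bundle, and $\ch_g$ multiplies the Chern character of each eigenbundle by the eigenvalue of $g$.

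At a point $y\in C$, choose the coordinates $x_j$ of Section \ref{log} to be eigenfunctions of $\gamma$, of weights $w_j$. Flat sections are annihilated by $\Lie\Gamma$, so the generator \eqref{generators} has weight $\sum r_jw_j$. The inverse of the denominator in \eqref{lefschetz} is $O(u^{-\sum_{w_j<0}w_j})$ at $0$ and $O(u^{-\sum_{w_j>0}w_j})$ at $\infty$. Hence \eqref{lefschetz} is a sum of terms that are $O(u^{b_0})$ at $0$ and $O(u^{-b_\infty})$ at $\infty$, where
$$b_0=\sum_{w_j>0}r_jw_j+\sum_{w_j<0}(1-r_j)|w_j|,\qquad b_\infty=\sum_{w_j>0}(1-r_j)w_j+\sum_{w_j<0}r_j|w_j|.$$
Since $0\le r_j\le1$, this proves (a).

If all $w_j\le0$, then every function of positive weight vanishes near $y$, and the component of $\bar Y$ through $y$ is mapped to $0$. So under the hypothesis of (b) some $w_j$ is positive. For $\cF^+$ all $r_j$ are positive, and therefore $b_0>0$. This proves (b).

For (c), use equivariant compactification and resolution to embed $\bar Y$ in a smooth projective $\Gamma$-variety $\hat Y$ in which the complement of $Y$ is a normal crossing divisor. By Section \ref{log}, the Euler character of $\cF^-$ on $\hat Y$, evaluated at $a\gamma(u)$, is the trace of $a$ on $\Lambda(Y,\cS)$. The set $\bar Y^\gamma$ is projective, so it is a union of components of $\hat Y^\gamma$. It remains to show that $b_0>0$ at every fixed point $y\notin\bar Y$.

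Suppose that all boundary coordinates at $y$ have weights $w_j\ge0$. Take a point whose boundary coordinates are small and non-zero and whose other coordinates vanish. It lies in $Y$. Under $\gamma(u)^{-1}$, as $u\to0$, it tends to a point in the component of $\hat Y^\gamma$ through $y$, hence to a point outside $\bar Y$. This is impossible, because $\gamma(u)^{-1}$ contracts $S$ and $p$ is proper. So some boundary coordinate has $w_j<0$. For $\cF^-$ it has $r_j<1$, and therefore $b_0>0$.
\end{proof}

\subsection{} We return to the setting of Section \ref{vertex}. For $f'\in X$ define
$$\res_{f'}:K^{\tilde L}(X)\to K^{\tilde Z'}(S'),\qquad \alpha\mapsto\alpha|_{S'}\otimes\det(X/X^{e'}).$$
We apply the preceding notions with $\Gamma=\tilde Z'$, and with $\gamma$ generated by a positive multiple of $z'$.

\begin{Lm}\label{unique}
Let $\alpha\in K^{\tilde L}(X)$. If $\res_{f'}\alpha$ is balanced and $\ell(\res_{f'}\alpha)=0$ for all $f'\in X$, then $\alpha=0$.
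\end{Lm}
\begin{proof}
Suppose that $\alpha$ is the direct image of a class of coherent sheaves on a closed union of orbits $C$. Let $Lf'$ be open in $C$. On the complement of $C\setminus Lf'$, which contains $S'$, the class $\alpha$ is the direct image of a class on $Lf'$. Such a class is determined by its fiber at $f'$, a virtual representation $V$ of $\tilde Z'$.

The slice meets the orbit transversally, at $f'$ only. So the Euler character of $\res_{f'}\alpha$ is the character of $V\otimes\det(X/X^{e'})$. At $a\gamma(u)$ it is a Laurent polynomial in $u$. By hypothesis it is bounded at $\infty$ and tends to zero at $0$, so it vanishes. Thus $V=0$, and by the localization sequence $\alpha$ comes from $C\setminus Lf'$. We conclude by induction on the number of orbits in $C$.
\end{proof}

\subsection{}\label{inout} Let $\Om=(f,\sigma)$ be a label at $(\xi,s)$. Choose an $L_0$-equivariant projective morphism $\tilde X_0\to X_0$ from a smooth irreducible variety, which is an isomorphism over $L_0f$ and makes the complement of $L_0f$ a normal crossing divisor. The pair $(L_0,X_0)$ depends only on $G^z$ and the triple. These fall into finitely many conjugacy classes, and we make one choice for each class. If $L_0=T$ we take $\tilde X_0=X_0$. The varieties
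$$\bar Y^\pm=L\times^{Q^\pm}\big(\tilde X_0\times_{X_0}(X_0\oplus X^\pm)\big)$$
are smooth, they have projective morphisms $p^\pm$ to $X$, and they contain $Y^\pm$ with normal crossing complement. Using the local systems $\cS_\tau$, define the \emph{incoming} and the \emph{outgoing} class of $\Om$ in $K^{\tilde L}(X)$ by
$$I(\Om)=[Rp^-_*\cF^-],\qquad O(\Om)=[Rp^+_*\cF^+].$$

\begin{Thm}\label{local}
The classes $O(\Om')$ of the labels at $(\xi,s)$ are linearly independent, and
$$I(\Om)=\sum_{\Om'}n_s(\Om,\Om')\,O(\Om').$$
\end{Thm}
\begin{proof}
Let $f'\in X$. Since $L\times S'\to X$ is smooth, the preimage of $S'$ in $\bar Y^\pm$ is smooth, has trivial normal bundle with fiber $X/X^{e'}$, and is transversal to all strata of the boundary. By base change and adjunction, $\res_{f'}I(\Om)$ and $\res_{f'}O(\Om)$ are the classes $\alpha^-$ and $\alpha^+$ of Lemma \ref{fixed} for these two preimages. In particular they are balanced.

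The preimage of $S'$ in $Y^-$ is $Y(f,f')$. By Lemma \ref{fixed}(c),
\begin{equation}\label{lI}
\ell(\res_{f'}I(\Om))=\Lambda(Y(f,f'),\cS_\tau).
\end{equation}
The identity component of $\tilde Z'$ acts trivially on this space, and $\ker(\tilde L\to L)$ acts by $e^{-\xi}$. So each irreducible constituent is the representation $\tau'$ of a label $\Om'=(f',\sigma')$, and it occurs $n_s(\Om,\Om')$ times.

The preimage of $S'$ in $Y^+$ is $Lf\cap S'$, and it is dense in the preimage in $\bar Y^+$. If $f'\notin Lf$ it avoids $f'$, so Lemma \ref{fixed}(b) applies. Suppose $f'=f$. The boundary of $\bar Y^+$ is $L$-stable and has smaller dimension than $Lf$, so its image misses $Lf$. As $S\cap\overline{Lf}=\{f\}$, the preimage of $S$ is a single point of $Y^+$. Therefore
\begin{equation}\label{lO}
\ell(\res_{f'}O(\Om))=\begin{cases}\tau&\text{if }f'=f,\\0&\text{if }f'\notin Lf.\end{cases}
\end{equation}
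This proves the linear independence. By \eqref{lI} and \eqref{lO}, Lemma \ref{unique} applies to the difference of the two sides of the asserted identity.
\end{proof}

\section{The path formula}

\subsection{} We now fix a label $\Om$ and let the time vary. The group $L_0=G^z\cap G^h$, the space $X_0=(\g^z)^{h=-2}$ and the variety $\tilde X_0$ do not depend on $s$. For each rational $s\ge0$, the representation $\sigma\otimes e^{-\xi(s)}$ defines a local system on $L_0f$, and hence sheaves $\cF^\pm$ on $\tilde X_0$. Put
$$\cG_s^\pm=\cF^\pm\otimes e^{\xi(s)}.$$
These are $L_0$-equivariant extensions of one and the same bundle $\omega\otimes(L_0\times^Z\sigma)$ on $L_0f$.

\begin{Lm}\label{grid}
There is a positive integer $D$, independent of $\Om$, with the following properties.
\begin{enumerate}
\item[(a)] $Dz\in P$.
\item[(b)] If $0\le s<s'$ and the open interval $(s,s')$ misses $\frac1D\Z$, then $\cG_s^+=\cG_{s'}^-$.
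\item[(c)] If $s\notin\frac1D\Z$, then $(L,X)=(L_0,X_0)$ at $(\xi(s),s)$, and $n_s(\Om,\Om')=\delta_{\Om,\Om'}$.
\end{enumerate}
\end{Lm}
\begin{proof}
We may fix $G^z$ and the triple, since there are finitely many conjugacy classes of these. The connected center of $G^z$ acts on $\sigma$ by a character with differential $(z,\cdot)$. Hence $z$ is the orthogonal projection of a weight to the center of $\g^z$. So $D_1z\in P$ for a fixed integer $D_1$.

Consider the polynomial on $X_0$
$$\Delta(x)=\prod_{j>0}\det\big(({\rm ad}\,x)^j:\g^{h=j}\to\g^{h=-j}\big)^j.$$
It is a semi-invariant of $L_0$ of weight $\sum_{\beta\in R}(\beta,h)\beta=cv$, with $c$ a positive rational constant. It does not vanish at $f$. Conversely, if $\Delta(x)\neq0$, the factor with $j=2$ shows that $[\Lie L_0,x]=X_0$, so $x\in L_0f$. Thus $\Delta$ vanishes on each boundary divisor of $\tilde X_0$, to some order $c_j>0$.

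The flat sections at time $s$ are the local sections of $L_0\times^Z\sigma$ on which $\Lie L_0$ acts by $\xi(s)$. They are obtained from the flat sections at time $0$ by multiplication by $\Delta^{s/c}$. So the exponents in \eqref{generators} of a fixed single valued section are $r_j(s)=r_j(0)-sc_j/c$. The numbers $r_j(0)$ have denominators dividing $D_1|\pi_0(Z)|$, because $\sigma^{\otimes D_1}\otimes e^{-D_1z}$ factors through $\pi_0(Z)$.

Choose a multiple $D$ of $D_1$ such that $\frac1D\Z$ contains all times at which a boundary exponent is an integer. We also require it to contain all isolated solutions of the equations $(\beta,\xi(s))=0$ and $(\beta,\xi(s))=s$, for $\beta\in R$. In the situation of (b), a boundary exponent lying in $(0,1]$ at time $s$ decreases and lies in $[0,1)$ at time $s'$, which proves (b). If $s\notin\frac1D\Z$, then $(L,X)=(L_0,X_0)$ and $\cG_s^-=\cG_s^+$. Hence $I(\Om)=O(\Om)$, and (c) follows from Theorem \ref{local}.
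\end{proof}

\subsection{} Let $\Theta_s^\pm$ be obtained from the Euler character $\chi(\tilde X_0,\cG_s^\pm)$ by the substitution
$$e^\nu\mapsto t^{(\nu-\xi(s),v)}e^\nu.$$
It is a series in a root of $t$. It has no negative powers of $t$, by Lemma \ref{fixed}(a) applied to $\tilde X_0\to X_0$ with $\gamma$ generated by a positive multiple of $v$. Let $W_0$ be the Weyl group of $L_0$, and define
\begin{equation}\label{M}
M_s^\pm(\Om)=\sum_{w\in W/W_0}w\Big(\Theta_s^\pm\prod_{(\beta,\xi(r))>r}\frac{te^\beta}{1-te^\beta}\prod_{(\beta,\xi(r))>0}\frac1{e^\beta-1}\Big),
\end{equation}
where $r=s\pm\varepsilon$ with $\varepsilon>0$ small, and the products are over roots. For $s=0$ we use only the sign $+$. By Weyl's formula, \eqref{M} is a series in non-negative powers of $t$ whose coefficients are virtual characters of $G$.

\begin{Prop}\label{evolution}
{\rm(a)} For rational $s>0$, we have $M_s^-(\Om)=\sum_{\Om'}n_s(\Om,\Om')M_s^+(\Om')$.

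{\rm(b)} For $s,s'$ as in Lemma \ref{grid}{\rm(b)}, we have $M_s^+(\Om)=t^{(s'-s)|v|^2}M_{s'}^-(\Om)$.
\end{Prop}
\begin{proof}
(a) Take representatives with $\xi(s)=\xi$ dominant, and let $W_L$ be the Weyl group of $L$. Computing along the fibration $\bar Y^\pm\to L/Q^\pm$, we find that $O(\Om)\otimes e^\xi$ and $I(\Om)\otimes e^\xi$ have the Euler characters
\begin{equation}\label{localchar}
\sum_{w\in W_L/W_0}w\Big(\chi(\tilde X_0,\cG_s^\pm)\prod_{\substack{(\beta,\xi)=s\\ \pm(\beta,z)<0}}\frac{e^\beta}{1-e^\beta}\prod_{\substack{(\beta,\xi)=0\\ \pm(\beta,z)<0}}\frac1{e^\beta-1}\Big),
\end{equation}
with the upper and the lower sign respectively. Since $s\,\xi(r)=r\xi-(r-s)z$, the roots in these products are precisely the roots in the corresponding products of \eqref{M} that satisfy $(\beta,\xi)=s$ and $(\beta,\xi)=0$.

Apply to \eqref{localchar} the substitution $e^\nu\mapsto t^{(\nu-\xi,\xi)/s}e^\nu$, which commutes with $W_L$. It replaces $e^\beta$ by $te^\beta$ in the first product and leaves the second product unchanged. The element $z$ acts trivially on $\tilde X_0$, and by the scalar $(\xi,z)$ on $\cG_s^\pm$. So the weights $\nu$ of $\chi(\tilde X_0,\cG_s^\pm)$ satisfy $(\nu-\xi,\xi)=s(\nu-\xi,v)$, and this character becomes $\Theta_s^\pm$. Now multiply by the $W_L$-invariant factor
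$$\prod_{(\beta,\xi)>s}\frac{te^\beta}{1-te^\beta}\prod_{(\beta,\xi)>0}\frac1{e^\beta-1}$$
and sum over $W/W_L$. The result is $M_s^\pm(\Om)$. These operations are linear and depend only on $(\xi,s)$, so (a) follows from Theorem \ref{local}.

(b) By Lemma \ref{grid}, the two series involve the same sheaf and the same products. The exponents of $t$ differ by $(\xi(s')-\xi(s),v)=(s'-s)|v|^2$.
\end{proof}

\subsection{} The end of a path is a dominant weight $\zeta$. Let $W_\zeta$ be its stabilizer, and put
$$\kappa_\zeta=\sum_{w\in W/W_\zeta}w\Big(e^\zeta\prod_{(\beta,\zeta)>0}\frac1{e^\beta-1}\Big).$$
This is the Euler character of the canonical bundle of a partial flag variety twisted by an ample line bundle. By the theorems of Kodaira and Borel--Weil, it equals $\chi_\lambda$ if $\lambda=\zeta-\sum_{(\beta,\zeta)>0}\beta$ is dominant, and it vanishes otherwise.

\begin{Prop}\label{expansion}
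For every label $\Om$,
$$M_0^+(\Om)=\sum_{\pi(0)=\Om}n(\pi)\,t^{\cE(\pi)}\kappa_{{\rm end}(\pi)},$$
and only finitely many of these paths have non-zero weight and energy below a given bound.
\end{Prop}
\begin{proof}
Let $s_1\in\frac1D\Z$ be positive. Applying the two parts of Proposition \ref{evolution} alternately, we obtain
\begin{equation}\label{partial}
M_0^+(\Om)=\sum_\pi n(\pi)\,t^{\cE(\pi)}M_{s_1}^+(\pi(s_1)).
\end{equation}
The sum is over the finitely many labelled trajectories on $[0,s_1]$ that start with $\Om$ and jump only at times in $\frac1D\Z$. Their weight and energy are computed on $[0,s_1]$. By Lemma \ref{grid}(c), a jump at any other time gives weight zero.

Fix $k\geq0$. Trajectories of energy greater than $k$ do not contribute to \eqref{partial} in degrees up to $k$. Let $c_0$ be the smallest value of $|h/2|$ on non-zero triples. Every speed satisfies $|v|\le|v|^2/c_0$, so a trajectory of energy at most $k$ stays in the ball of radius $|z|+k/c_0$ about the origin. Choose $s_1$ larger than $(\beta,\xi)$ for all roots $\beta$ and all $\xi$ in this ball.

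At the position $\zeta$ reached by such a trajectory, $X=0$ at all times $s\ge s_1$. There is then only one label. It has $f=0$, its transition numbers are $1$, and $M_{s_1}^+=\kappa_\zeta$. So the trajectories of energy at most $k$ extend uniquely to paths, with the same weight and energy, and every path of non-zero weight and energy at most $k$ arises in this way. The formula therefore holds in degrees up to $k$.
\end{proof}

\subsection{} We can now prove the main result.

\begin{Thm}\label{main}
For dominant weights $\lambda$ and $\mu$, we have $m_{\lambda\mu}(t)=\sum_\pi n(\pi)t^{\cE(\pi)-N}$, summed over the paths with $\pi(0)=\Om_\mu$ and ${\rm end}(\pi)=\lambda+2\rho$.
\end{Thm}
\begin{proof}
Let $A$ be the set of simple roots orthogonal to $\mu$. For $\Om_\mu$ we have $v=v_A$, $L_0=T$ and $\cG_0^+=\omega_{X_0}\otimes e^\mu$. Hence
$$\Theta_0^+=e^\mu\prod_{\beta\in A}\frac{te^\beta}{1-te^\beta}.$$
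For small $r>0$ the point $\xi(r)$ is regular and dominant, and $(\beta,\xi(r))>r$ exactly for $\beta\in R^+\setminus A$. Comparing \eqref{M} with \eqref{kostka} gives
$$M_0^+(\Om_\mu)=t^N\sum_\lambda m_{\lambda\mu}(t)\chi_\lambda.$$
By Lemma \ref{torus}, $Z^\circ$ is a torus for every label on a path of non-zero weight that starts with $\Om_\mu$. For the last label $Z=G^\zeta$, so the end $\zeta$ is regular. Then $\kappa_\zeta=\chi_{\zeta-2\rho}$ if $\zeta-2\rho$ is dominant, and $\kappa_\zeta=0$ otherwise. The theorem follows from Proposition \ref{expansion}.
\end{proof}

\subsection{} Let $\cO=Gf$ be a nilpotent orbit. For $z=0$ we have $\pi_0(Z)=\pi_1(\cO)$. So the labels with $z=0$ and nilpotent part in $\cO$ correspond to the irreducible representations $\sigma$ of $\pi_1(\cO)$.

\begin{Thm}\label{orbits}
The graded character of $\C[\cO,\sigma]$ is
$$\sum_\pi n(\pi)\,t^{\cE(\pi)-\frac12\dim\cO}\kappa_{{\rm end}(\pi)},$$
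summed over the paths that start with $\Om=(0,e,h,f,\sigma)$.
\end{Thm}
\begin{proof}
Let $Q$ be the parabolic subgroup with Lie algebra $\g^{h\le0}$. The variety
$$\bar Y=G\times^Q\big(\tilde X_0\times_{X_0}\g^{h\le-2}\big)$$
is a resolution of $\overline\cO$ that contains $\cO$ with normal crossing complement. Formula \eqref{M} says that $M_0^+(\Om)$ is the graded Euler character of the sheaf $\cF^+$ on $\bar Y$ attached to the local system $\sigma$.

Let $\psi:Y'\to\bar Y$ be an equivariant resolution of the normalization of $\bar Y$ in $\widetilde\cO$. Then $\cF^+=(\psi_*\omega_{Y'}\otimes\sigma)^{\pi_1(\cO)}$, since both sides consist of the locally square integrable forms. The Grauert--Riemenschneider theorem, applied to $\psi$ and to $Y'\to\overline\cO$, shows that $\cF^+$ has no higher cohomology.

The symplectic volume form of $\cO$ is invariant and has degree $\frac12\dim\cO$. It extends regularly to $\bar Y$ \cite{Hi,Pan}, and hence to $Y'$. Every regular function on $\widetilde\cO$ extends to $Y'$ as well, because $\widetilde\cO$ has a complement of codimension at least two in the normalization of $\overline\cO$ in $\widetilde\cO$. Thus $H^0(\bar Y,\cF^+)$ is $\C[\cO,\sigma]$ times the volume form. Now apply Proposition \ref{expansion}.
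\end{proof}

\section{Finiteness}

\subsection{} Index the labels at $(\xi,s)$ by the pairs $(f,\tau)$ of Section \ref{vertex}, and regard $n_s$ as a square matrix.

\begin{Thm}\label{finite}
{\rm(a)} The matrix $n_s$ depends only on $(L,X,\xi+P)$. It is the identity matrix for all but finitely many such triples.

{\rm(b)} On a path of non-zero weight there are at most $(2N+1)(N+1)$ times at which the label changes or the transition number differs from $1$. Consequently $n(\pi)$ is bounded by a constant depending only on $R$.
\end{Thm}
\begin{proof}
(a) The group $\tilde L$, the pairs $(f,\tau)$ and the spaces in Definition \ref{transition} are determined by $(L,X,\xi+P)$. The pair $(L,X)$ is determined by two subsets of $R$. By Lemma \ref{grid}(c), the matrix is the identity unless $s\in\frac1D\Z$. In that case the positions $\xi=z+sv$ of all labels have bounded denominators, by Lemma \ref{grid}(a). So they fall into finitely many classes modulo $P$.

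(b) For positive $r\notin\frac1D\Z$, consider along the path the integer
$$d(r)=\#\{\beta\mid(\beta,\xi(r))>0\}+\#\{\beta\mid(\beta,\xi(r))\ge r\}.$$
It is locally constant and lies between $0$ and $2N$. At a transition from $\Om$ to $\Om'$ at time $s$, the description of the roots following \eqref{localchar} and Lemma \ref{Ypm} give
$$d(s-\varepsilon)-d(s+\varepsilon)=\dim(L\times^ZS)-\dim Lf'=\dim(L^f/Z)+\codim_XLf'\ge0.$$
Suppose that this is zero, so that $L^f=Z$ and $Lf'$ is dense in $X$. If $Lf=Lf'$, then $Y(f,f')$ is a point and $n_s(\Om,\Om')=\delta_{\Om,\Om'}$. Otherwise $f\in\overline{Lf'}\setminus Lf'$. Since $Lf'$ is closed in $Gf'\cap X$, it follows that $\dim Gf<\dim Gf'$.

So at each of the times being counted, the pair $(d,-\dim Gf)$ decreases lexicographically, and at other times it does not increase. As $\dim Gf$ is even and at most $2N$, this pair takes at most $(2N+1)(N+1)$ values. The last claim follows from (a).
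\end{proof}

\subsection{}\label{compute} The matrices can be found without constructing any resolution. The group $K^{\tilde L}(X)$ is the ring of virtual characters of $\tilde L$. In these terms, $\res_{f'}$ is restriction to $\tilde Z'$ followed by multiplication by a fixed linear character. By Lemma \ref{unique}, $O(\Om)$ is the unique virtual character whose restrictions are balanced and satisfy \eqref{lO}. These are linear conditions.

Solving them at time $s-\varepsilon$, where $(L,X)=(L_0,X_0)$, gives the Euler character of $\cG_{s-\varepsilon}^+=\cG_s^-$. Formula \eqref{localchar} then gives $I(\Om)$, and \eqref{lI} gives the transition numbers.

\section{Comparison with Kostant partitions}

\subsection{}\label{partitions} In Lusztig's alternating sum, the term indexed by the identity of $W$ counts all Kostant partitions of $\lambda-\mu$ by their number of parts. We explain how these appear in Theorem \ref{main}.

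Let $\pi$ be a path of non-zero weight in that theorem, and suppose that its position $\xi(s)$ is regular for all $s>0$. By Proposition \ref{regular}, $n(\pi)=1$. Call a root \emph{active} while it belongs to the set $A$ of the current label. For $\beta\in R^+$, the function $(\beta,\xi(s))-s$ is non-negative for small $s$ and negative for large $s$. At a zero $s>0$, its one-sided derivatives are $0$ or at most $-1$, according as $\beta$ is active on that side or not. Hence, once negative, it stays negative.

The condition $A\cup A'=B$ now shows that each positive root is active during exactly one time interval, of positive length. During this interval $a_\beta$ increases, at a rate equal to the coefficient of $\beta$ in $v_A$. The condition $a=a'$ says that $a_\beta$ is an integer at both ends. Write its total increase as $k_\beta+1$, with $k_\beta\in\Z_{\ge0}$. Since $|v_A|^2$ is the sum of the coefficients of $v_A$, we obtain
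$$\lambda-\mu=\sum_{\beta\in R^+}k_\beta\beta,\qquad \cE(\pi)-N=\sum_{\beta\in R^+}k_\beta.$$
The Kostant partition $(k_\beta)$ determines the path. Indeed, $\beta$ becomes active when $(\beta,\xi(s))$ would otherwise drop below $s$, and it stays active until it has moved the position by $(k_\beta+1)\beta$. This completes the proof of Theorem \ref{T2}.

For $SL_2$, with positive root $\alpha$, there is one path for each $\lambda=\mu+k\alpha$, $k\geq0$. It waits at $\mu$ until $s=(\alpha,\mu)$ and then moves to $\lambda+\alpha$. Its energy is $k+1$, so $m_{\lambda\mu}(t)=t^k$.

\subsection{} The component groups enter through the paths that meet the walls. We work this out in type $G_2$. Let $\alpha_1$ be the short and $\alpha_2$ the long simple root, with $(\alpha_1,\alpha_1)=2$, and let $\theta=3\alpha_1+2\alpha_2$. By Lemma \ref{torus} we need only the labels for which $Z^\circ$ is a torus.

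There are none at the origin for $s>0$. At the other points of the walls $L\cong GL_2$, and there are none if $\dim X\le1$. If $\dim X=2$, then $f\neq0$ and $Y(f,f)\cong\C$, so the transition number is zero. The only remaining points are $\xi=s\theta/3$, where $X$ is the space of binary cubics.

A cubic $f_1$ with distinct roots has $Z=S_3$. It carries three labels: the trivial character, the sign character $\epsilon=e^\theta|_Z$, and the reflection representation $\varrho$. A cubic $f_2\in\g_{-\alpha_1-\alpha_2}$ has a double root, and it carries one label if $s\in3\Z$ and none otherwise. A cubic $f_3\in\g_{-\alpha_2}$ has a triple root, and it carries one label if $s\in\Z$ and none otherwise. The following transition numbers are $1$, and all others are $0$.
$$
\begin{array}{l|l}
\text{all }s&\sigma\to\sigma\quad\text{for }\sigma=1,\epsilon,\varrho\\[2pt]
s\in1+3\Z&f_3\to\epsilon^{(s-1)/3}\\[2pt]
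s\in2+3\Z&\epsilon^{(s+1)/3}\to f_3\\[2pt]
s\in3\Z&f_3\leftrightarrow\varrho,\quad f_2\leftrightarrow\varrho,\quad f_2\leftrightarrow\epsilon^{s/3},\quad f_2\to f_2
\end{array}
$$

Indeed, $Y(f_1,f_1)$ is a point. For $f_2$, the variety $Y^-$ parametrizes cubics with a chosen simple root, and $\cS_\tau$ is trivial. So $Y(f_2,f_1)$ consists of three points, and $Y(f_2,f_2)\cong\C\sqcup\C^*$.

For $f_3$ we have $\bar Y^-=\mathbb P^1\times X$ and $I(f_3)=\omega_X\otimes V\otimes e^{-\xi}$. Here $V$ is the space of sections of the line bundle on $\mathbb P^1$ of weight $\xi-\alpha_1-(1-p)\alpha_2$, where $p$ is the fractional part of $s/3$. Its restriction to $S_3$ is $\varrho$, $\epsilon^{(s-1)/3}$ or $0$, for $p=0$, $\frac13$ or $\frac23$. The weights of $\res_{f_2}I(f_3)$ and $\res_{f_3}I(f_3)$ are all positive, so there are no other transitions from $f_3$.

The remaining entries follow by symmetry. The map $(g,x)\mapsto(g^{-1},gx)$ exchanges the two slices in $\{(g,x)\in\tilde L\times S\mid gx\in S'\}$, and passing to a principal torus bundle does not change $\Lambda$. Hence $n_s(\Om,\Om')=n_{s'}(\Om',\Om)$ whenever $s+s'\in6\Z$.

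With Proposition \ref{regular}, this table makes Theorem \ref{main} fully explicit for $G_2$. For example, take $\lambda=\theta$ and $\mu=0$. In the coordinates $((\alpha_1,\xi),(\alpha_2,\xi))$, the two paths are
\begin{gather*}
(0,0)\to(\tfrac13,\tfrac13)\to(0,1)\to(0,5)\to(2,3)\to(2,9),\\
(0,0)\to(\tfrac43,\tfrac43)\to(0,4)\to(0,8)\to(2,6)\to(2,9).
\end{gather*}
They run along the wall with the labels $1$ and $\epsilon$ respectively. Their energies are $7$ and $11$, and subtracting $N=6$ gives the exponents $1$ and $5$ of $G_2$.

\end{document}
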